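\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\CC{\mathbb{C}}
\def\1{\mathbf{1}}
\def\eps{\varepsilon}
\def\G{\mathcal{G}}
\def\BH{\mathcal{H}}
\def\Sg{\mathcal{S}}
\def\K{\mathcal{K}}
\def\Er{\mathcal{E}}
\def\A{\mathcal{A}}
\def\ai{\mathfrak{a}}
\def\ee{\mathsf{e}}
\def\vv{\mathsf{v}}
\def\tr{\operatorname{tr}}
\def\per{\operatorname{per}}
\def\ToD{\overset{D}{\longrightarrow}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The spectral edge of the Bethe Hessian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the local statistics at the lower spectral edge of the Bethe Hessian of an
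Erd\H{o}s--R\'enyi graph, or of a stochastic block model, with fixed mean degree $d>1$.
Apart from finitely many outliers, the smallest eigenvalues converge on the scale $N^{-2/3}$
to the Airy$_1$ process. As a consequence, the number of negative eigenvalues takes its
predicted value with limiting probability about $0.83$, and not $1$. The non-backtracking
eigenvalues near $\sqrt d$ converge on the scale $N^{-1/3}$ to the square roots of the Airy points.
\end{abstract}

\section{Introduction}

This paper is about two matrices attached to a sparse random graph $\G$ on $N$ vertices.
Let $A$ be the adjacency matrix and $D$ the diagonal matrix of degrees. The first matrix is
the {\em Bethe Hessian}
\[ \BH(r) = (r^2-1)I - rA + D~. \]
The second is the {\em non-backtracking matrix} $B$, indexed by the directed edges of $\G$,
with $B_{(u,v),(v',w)} = \1\{v=v',\, w\neq u\}$. By the Ihara--Bass formula \cite{Ba}, the
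eigenvalues of $B$ other than $\pm1$ are the zeros of $\det\BH(r)$ other than $\pm 1$, with the
same multiplicities.

The graph is drawn from a stochastic block model. Fix a probability vector
$(\pi_a)_{a=1}^q$ with positive entries, and a symmetric $q\times q$ matrix $Q$ with
non-negative entries, such that
\[ \sum_{a'} Q_{aa'}\pi_{a'} = d > 1~, \qquad 1\le a\le q~. \]
Each vertex $u$ has a class $\sigma(u)$, and class $a$ contains $\pi_aN+O(N^{3/5})$ vertices.
Distinct vertices $u,v$ are joined independently with probability
$P_{uv}=Q_{\sigma(u)\sigma(v)}/N$. We assume that some power of
$M=(\sqrt{\pi_a}\,Q_{aa'}\sqrt{\pi_{a'}})$ has positive entries, and that $\pm\sqrt d$ are not
eigenvalues of $M$. Let $k_+$ and $k_-$ be the numbers of eigenvalues of $M$ above $\sqrt d$ and
below $-\sqrt d$. All these parameters stay fixed as $N\to\infty$. The Erd\H{o}s--R\'enyi graph
$G(N,d/N)$ is the case $q=1$, with $k_+=1$ and $k_-=0$.

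Three lines of earlier work lead to our question.

\medskip\noindent{\bf (A)} For the adjacency matrix of $G(N,d/N)$, Tracy--Widom fluctuations at the
edge are known when $d$ grows as a power of $N$; see Erd\H{o}s, Knowles, Yau and Yin \cite{EKYY},
Lee and Schnelli \cite{LS}, and, after a random shift, Huang and Yau \cite{HY}. For dense graphs
such fluctuations underlie the tests of Bickel and Sarkar \cite{BS} and Lei \cite{Le}.
Huang, McKenzie and Yau \cite{HMY} proved edge universality for random {\em regular} graphs of fixed
degree. For $G(N,d/N)$ with fixed $d$ it fails, because the extreme eigenvalues of $A$ are produced by the
vertices of largest degree (see Hiesmayr and McKenzie \cite{HM}).

\medskip\noindent{\bf (B)} Krzakala et al.\ \cite{Kr} proposed to use $B$ in place of $A$ for this reason.
Order the eigenvalues of $B$ so that $|\lambda_1|\ge|\lambda_2|\ge\cdots$, and put $k_0=k_++k_-$. Bordenave,
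Lelarge and Massouli\'e \cite{BLM} proved that the first $k_0$ of them converge to eigenvalues of $M$, and
that $|\lambda_{k_0+1}|\le\sqrt d+o(1)$. They conjectured the matching lower bound $\sqrt d-o(1)$ for
$G(N,d/N)$, and McKenzie \cite{Mc} has recently proved it.

\medskip\noindent{\bf (C)} Saade, Krzakala and Zdeborov\'a \cite{SKZ} introduced $\BH(\pm\sqrt d)$ as a
symmetric substitute for $B$. Using the cavity method, they predicted that the bulk of the spectrum of
$\BH(r)$ touches zero at $r=\sqrt d$, and that the negative eigenvalues are precisely the informative
ones. Thus $\BH(\pm\sqrt d)$ should have $k_\pm$ negative eigenvalues. Stephan and Zhu \cite{SZ} proved
this with a margin: for $d\ge2$, with probability tending to one, exactly $k_\pm$ eigenvalues lie below
$-\eps$, where $\eps$ is a small constant or $\log^{-a}N$, $0<a<1$. Dong and McKenzie \cite{DM}
extended their theorem to all $d>1$.

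\medskip
The remaining question is what happens at zero itself. On which scale does the edge of $\BH(\sqrt d)$
fluctuate, with which law, and is the margin necessary? Here are the answers. Let
$\ai_1>\ai_2>\cdots$ be the Airy$_1$ point process, so that $\ai_1$ has the Tracy--Widom distribution
function $F_1$ \cite{TW}.

\begin{thm}\label{th:BH}
Let $r=r_N$ be real, possibly random, and suppose that $N^{1/3}(r/\sqrt d-1)$ converges in probability to a constant
$\xi$. Let $\eta_1\le\eta_2\le\cdots$ be the eigenvalues of $\BH(r)$. Then
$N^{2/3}\eta_{k_+}\to-\infty$ in probability, and for every fixed $p$
\[ \frac{N^{2/3}}{d-1}\,\big(\eta_{k_++1},\dots,\eta_{k_++p}\big)
   \ToD \big(\xi^2-\ai_1,\dots,\xi^2-\ai_p\big)~. \]
\end{thm}

The theorem applies, with $\xi=0$, to $r=\sqrt d$ and to the square root of the empirical mean degree.
For either choice we obtain:

\begin{cor}
The number of negative eigenvalues of $\BH(r)$ converges in distribution to $k_++\#\{i:\ai_i>0\}$. It
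equals $k_+$ with limiting probability $F_1(0)\approx0.83$. For a sequence $\eps_N\ge0$, one has
$\PP\{\eta_{k_++1}\ge-\eps_N\}\to1$ if and only if $N^{2/3}\eps_N\to\infty$.
\end{cor}

So the prediction in (C) needs a margin, and $N^{-2/3}$ is the threshold for its size.
The next result describes the spectrum of $B$ near $\sqrt d$, on both sides of the circle
$|\lambda|=\sqrt d$.

\begin{thm}\label{th:NB}
In the vague topology of measures on $\CC$,
\[ \sum_i\delta_{N^{1/3}(\lambda_i/\sqrt d-1)}
   \ToD \sum_i\big(\delta_{\sqrt{\ai_i}}+\delta_{-\sqrt{\ai_i}}\big)~. \]
\end{thm}

The limit lives on a cross: it has finitely many real points and infinitely many imaginary ones.
Finally, we make both bounds in (B) quantitative.

\begin{thm}\label{th:rad}
For every $\eps>0$, with probability tending to one,
\[ 1-\eps N^{-1/3}\le\frac{|\lambda_{k_0+1}|}{\sqrt d}\le1+N^{-1/3}\log^{2/5}N~. \]
\end{thm}

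By Theorem~\ref{th:NB}, the exponent $1/3$ in the upper bound cannot be improved. To our knowledge, all three theorems are new already for
$G(N,d/N)$.

\medskip
The main idea comes from Sodin's paper on band matrices \cite{So}, which builds on his work with
Feldheim \cite{FS} and on Soshnikov's \cite{S}. One expands spectral quantities in non-backtracking
paths of length about $N^{1/3}$, and sorts the paths by diagrams. If the classical random walk
mixes along the edges of a diagram, the diagram has the same weight as for a Wigner matrix, and the
limit can be read off from the Wigner case. (Liu and Zou \cite{LZ} have developed this principle
for general variance profiles.)

In \cite{So}, Chebyshev polynomials connect the paths to the spectrum. This requires a
regular graph. For an irregular graph, the generating function of the paths is the inverse of the
Bethe Hessian, and two new difficulties arise.

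First, at bounded degree the expectations are dominated by rare dense subgraphs, the tangles of
Friedman \cite{Fr}. In \cite{BLM} these are handled for paths of logarithmic length. We delete only
the terms whose {\em repeatedly traversed} edges form an atypical graph, so that the other edges remain
centred. (Discarding the terms indexed by dense subgraphs is familiar from low-degree computations; see
e.g.\ \cite{DDL}.) Second, the expansion is available only for $r$ somewhat larger than $\sqrt d$, and
the matrices $\BH(r)$ do not commute. We transfer the resolvent identity from the Wigner case, with
polynomially small errors, and use it to continue to $r=\sqrt d$ and beyond.

Section~\ref{s:p} states the comparison with Wigner matrices. It is proved in
Sections~\ref{s:good}--\ref{s:comp} and applied in Section~\ref{s:gf}. Section~\ref{s:pen} is a digression on
quadratic matrix pencils. The theorems are proved in Section~\ref{s:pr}, and Section~\ref{s:cr}
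treats the edge $-\sqrt d$ and lists some open questions.

\medskip\noindent{\bf Notation:} Positive constants $C,c$ may depend on the model and vary between
occurrences; $N$ is always large. An event is {\em likely} if its probability is at least $1-N^{-c}$
for some $c>0$. A random variable $x$ is {\em small} if $|x|\le N^{-c}$ is likely for some $c>0$.
We write $x\prec y$ if $|x|\le N^\eps y$ is likely for every $\eps>0$. The operator norm is $\|\cdot\|$,
and $\|\cdot\|_p$ is the Schatten norm. A matrix is small if its operator norm is, and $\approx$
means that the difference is small. The coefficient of $t^p$ in $f$ is $[t^p]f$.

\section{Preliminaries}\label{s:p}

Throughout the paper,
\[ m=N^{1/3}~,\qquad L=\log N~,\qquad \kappa=L^{2/5}~,\qquad n_0=\lfloor mL^{7/10}\rfloor~. \]
We compare two real symmetric matrices with zero diagonal. The first has entries
$X_{uv}=(A_{uv}-P_{uv})/\sqrt d$. The second, $Y$, has independent uniform entries $\pm N^{-1/2}$ above the diagonal.

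A path $u_0u_1\cdots u_n$ in the complete graph is {\em non-backtracking} if $u_{j+2}\ne u_j$ for all $j$.
It is a {\em cycle} if in addition $u_n=u_0$ and $u_{n-1}\ne u_1$; here repetitions of vertices are allowed.
Let $W$ be a real symmetric matrix with zero diagonal. Denote by $W^{(n)}_{uv}$ the sum of
$\prod_j W_{u_ju_{j+1}}$ over the non-backtracking paths of length $n$ from $u$ to $v$, with $W^{(0)}=I$.
Let $B_W$ be indexed by the directed edges of the complete graph, with entries
$(B_W)_{(u,v),(v',w)}=W_{vw}\1\{v=v',\,w\ne u\}$. Then $\tr B_W^n$ is the analogous sum over cycles. Set
\[ H_W(z)_{uv}=-\frac{zW_{uv}}{1-z^2W_{uv}^2}\quad(u\neq v)~,\qquad
   H_W(z)_{uu}=1+\sum_v\frac{z^2W_{uv}^2}{1-z^2W_{uv}^2}~. \]
In particular,
\begin{equation}\label{eq:HA}
H_{A/\sqrt d}(z)=\frac{\BH(r)}{r^2-1}~,\qquad r=\sqrt d/z~.
\end{equation}

\begin{lemma}\label{l:ihara} For $z$ near zero,
\[ H_W(z)^{-1}=\sum_{n\ge0}z^nW^{(n)}~,\qquad
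   \det(I-zB_W)=\det H_W(z)\prod_{u<v}(1-z^2W_{uv}^2)~. \]
\end{lemma}

\begin{proof}
The second identity is the weighted Ihara--Bass formula of Watanabe and Fukumizu \cite{WF}. The first is
also standard. Fix $w$, let $g_u=\sum_nz^nW^{(n)}_{uw}$, and let $g_{uv}$ be the contribution of the paths whose first
step is $uv$. Then $g_{uv}=zW_{uv}(g_v-g_{vu})$. Solve this equation together with the one for $g_{vu}$,
and substitute into $g_u=\delta_{uw}+\sum_vg_{uv}$.
\end{proof}

A {\em configuration} $\gamma$ of type $(j,i)$ is a list of $j$ non-backtracking paths and $i$ cycles,
all of positive length. Its $\mu=2j+i$ {\em marks} are the two endpoints of each path and the starting
point of each cycle. Let $|\gamma|$ be the total length, and $W_\gamma$ the product of the entries of $W$ over all the steps.

\begin{dfn}
A {\em statistic} is a polynomial $F(W)=\sum_\gamma c(\gamma)W_\gamma$, where $\gamma$ runs over the configurations of one type,
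$1\le\mu\le L^{9/10}$, and the deterministic coefficients satisfy
\[ |c(\gamma)|\le m^{-\mu}\,e^{-\kappa|\gamma|/(10m)}\,\1\{|\gamma|\le mL^{3/4}\}~. \]
It is {\em symmetric} if $c(\gamma)$ is invariant under permutations of the $N$ vertices.
\end{dfn}

The main technical statement is the following.

\begin{prop}\label{p:main}
There is a likely event $\Omega_0$ such that, uniformly in the statistic $F$:
\begin{enumerate}
\item $\EE|F(X)|^2\1_{\Omega_0}+\EE|F(Y)|^2\le(C\mu)^{C\mu}=N^{o(1)}$;
\item if $F$ is symmetric, and $\Omega\subset\Omega_0$ and $\Omega'$ are likely, then
\[ |\EE F(X)\1_\Omega-\EE F(Y)\1_{\Omega'}|\le N^{-c}~. \]
\end{enumerate}
\end{prop}

Markov's inequality gives the form that we use most often.

\begin{cor}\label{c:tr}
Let $F$ be a linear combination of a bounded number of statistics, with coefficients $O(L^C)$. Then
$F(X),F(Y)\prec1$. If the statistics are symmetric, $F\ge0$, and $F(Y)$ is small, then $F(X)$ is small.
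\end{cor}

We need two facts about $Y$. Let $a_1\ge a_2\ge\cdots$ be the eigenvalues of $\A=m^2(Y-2)$.

\begin{thm}[Soshnikov \cite{S}; see also \cite{FS}]\label{th:sosh}
For fixed $p$, $(a_1,\dots,a_p)\ToD(\ai_1,\dots,\ai_p)$. For fixed $\tau>0$, every moment of
$\tr(Y/2)^{2\lfloor\tau m^2\rfloor}$ is bounded as $N\to\infty$.
\end{thm}

\section{Paths in small subgraphs}\label{s:good}

For a graph $\Sg$, let $A_\Sg$ be its adjacency matrix, so that $A_\Sg^{(\ell)}$ counts its non-backtracking paths.
Put $\omega=d^{-1/2+1/2000}$, and call $\Sg$ {\em good} if
\[ \Big\|\sum_{\ell\ge0}\omega^\ell A_\Sg^{(\ell)}\Big\|\le N^{1/1000}~. \]
A subgraph of a good graph is good. (For related spectral bounds on small subgraphs of expanders, see \cite{HMMP}.)

\begin{prop}\label{p:good}
The following event $\Omega_0$ is likely: all the degrees of $\G$ are at most $L$, and every subgraph of $\G$ with
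at most $N^{0.34}$ edges is good.
\end{prop}

A {\em pseudoforest} is a graph in which no component has more edges than vertices. It can be oriented so
that all out-degrees are at most one; let $O$ be the $0$--$1$ matrix of this orientation. In a non-backtracking
path, a step against the orientation cannot be followed by a step along it. Hence for a pseudoforest $\mathcal F$,
entrywise,
\begin{equation}\label{eq:pf}
A_{\mathcal F}^{(\ell)}\le\sum_{i=0}^\ell O^i(O^T)^{\ell-i}~.
\end{equation}
In particular, the entries are at most $\ell+1$.

\begin{lemma}\label{l:geom}
For a suitable $C_0\ge1$, the following properties of $\G$ are likely.
\begin{description}
\item[(a)] The degrees are at most $L$, and each ball of radius $\ell\le L$ has at most $L^4d^\ell$ vertices.
\item[(b)] Each subgraph with $\ee\le N^{0.34}$ edges and $\vv$ vertices has $\ee-\vv\le C_0\ee/L$.
\item[(c)] Any two vertices (possibly equal) are joined by at most $L^C$ non-backtracking paths of length
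$\ell_0=\lfloor0.9\log_dN\rfloor$.
\end{description}
\end{lemma}

\begin{proof}
The row sums of $P$ are at most $d'=d+O(N^{-2/5})$.

(a) A degree exceeds $L$ with probability at most $(ed'/L)^L$. The sizes $s_i$ of the spheres around a vertex satisfy
$\EE e^{xs_{i+1}}\le\EE e^{d'(e^x-1)s_i}$ for $x\geq 0$. Iterating from $x=d^{-\ell}L^{-3/2}$ gives $\EE e^{xs_\ell}\le2$.
Thus $\PP\{s_\ell>L^3d^\ell\}\le2\exp(-L^{3/2})$, and a union bound applies.

(b) The expected number of subgraphs with $\ee-\vv=s\ge1$ is at most
\[ \binom N\vv\binom{\vv^2}{\ee}(C/N)^\ee\le C^\ee(\vv/N)^s\le C^\ee N^{-0.66s}~. \]
If $s>C_0\ee/L$ and $C_0$ is large, this is at most $N^{-s/2}$. Now sum over $s\ge1$ and $\ee\le sL$.

(c) Let $\mathcal U$ be the union of the paths in question. Build it from the two given vertices, following
the paths one after another. The new edges come in {\em ears}: an ear starts at a vertex already seen, passes through new
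vertices, and stops on reaching a vertex already seen (possibly one of its own). Ears have length at most $\ell_0$.
The expected number of systems of $30$ successive ears in $\G$, starting from any pair of vertices, is at most
\[ N^2\big(CL^3d^{\ell_0}/N\big)^{30}=N^{-1+o(1)}~. \]
So it is likely that every $\mathcal U$ has fewer than $30$ ears. In this case $\mathcal U$ is a subdivision of a graph of bounded size, and the
paths in $\mathcal U$ of length $\ell$ from a given vertex cover at most $C\ell$ edges. For $\ell\le cL$, these edges form a
pseudoforest by (b). By (\ref{eq:pf}), there are then at most $CL^2$ such non-backtracking paths. Finally, cut a path of length $\ell_0$ into a bounded
number of pieces of length at most $cL$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:good}]
Assume (a)--(c), and let $\Sg\subset\G$ have at most $N^{0.34}$ edges.

For any non-negative weights $w$ on the edges of $\Sg$, there is a pseudoforest $\mathcal F\subset\Sg$ with
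\begin{equation}\label{eq:greedy}
w(\Sg\setminus\mathcal F)\le(C_0/L)\,w(\Sg)~.
\end{equation}
Indeed, go through the edges in order of decreasing weight, and keep an edge if the kept edges still form a
pseudoforest. Pseudoforests are the independent sets of the bicircular matroid. Hence the number of edges rejected among the
first $j$ is the sum of $(\ee-\vv)_+$ over the components formed by these $j$ edges. By (b), it is at most $C_0j/L$.
Summation by parts yields (\ref{eq:greedy}).

Let $1\le \ell\le L/(2C_0)$, and let $f\ge0$ be a unit Perron vector of $A_\Sg^{(\ell)}$. Give each non-backtracking path of length $\ell$ from $u$ to
$v$ the mass $f(u)f(v)$. Let $w$ of an edge be the total mass of the paths through it, so that
$w(\Sg)\le\ell\|A_\Sg^{(\ell)}\|$. By (\ref{eq:greedy}), the paths that leave $\mathcal F$ carry at most half of the mass.
The matrix $(O^i)^TO^i$ is diagonal, with entries at most $L^4d^i$ by (a). Therefore (\ref{eq:pf}) gives
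\[ \|A_\Sg^{(\ell)}\|\le2\|A_{\mathcal F}^{(\ell)}\|\le2(\ell+1)L^4d^{\ell/2}~. \]
Since $A_\Sg^{(\ell+\ell')}\le A_\Sg^{(\ell)}A_\Sg^{(\ell')}$ entrywise, we get $\|A_\Sg^{(\ell)}\|\le L^Cd^{\ell/2}$ for all
$\ell\le\ell_0$. By (c),
\[ \omega^{\ell_0}\|A_\Sg^{(\ell_0)}\|\le N^{-0.44}\cdot2N^{0.34}L^C\le1/2~. \]
Using submultiplicativity once more, we bound the norm in the definition of a good graph by
$2L^C\sum_{\ell<\ell_0}d^{\ell/2000}\le N^{1/1000}$.
\end{proof}

\section{Diagrams}\label{s:diag}

In this section we fix a type with $\mu\le2L^{9/10}$, and a division of the paths and cycles into two {\em groups}, $a=1,2$. The second group may
be empty. A {\em shape} is a configuration, taken up to permutations of the vertices, in which
$|\gamma|\le2mL^{3/4}$ and every edge that appears is traversed at least twice. Let $\ee$ and $\vv$ be the numbers of
its edges and vertices, and $s=\ee-\vv$. Note that $\ee\le mL^{3/4}$.

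The {\em diagram} of a shape is the multigraph obtained by suppressing the unmarked vertices of degree two.
Let it have $V$ vertices and $E$ edges, so that $E-V=s$. We call its edges {\em chains}. As the paths do not
backtrack, every traversal of a chain runs from one end to the other. A chain is {\em thick} if it is traversed at least three times.
It is {\em long} if it is not thick and its length exceeds $L^2$. Let $f$ be the number of chains that are not long.

Let $\delta_v$ be the degree of a vertex $v$ of the diagram, and $\mu_v$ the number of marks at $v$. A vertex of degree one carries at least two marks,
since every traversal of its edge begins or ends a path. Thus $\delta_v+\mu_v\ge3$ for all $v$, and
\begin{equation}\label{eq:euler}
h:=\sum_v(\delta_v+\mu_v-3)=3s+\mu-E\ge0~.
\end{equation}
Put $\Delta=f+h$. Call the shape {\em regular} if $\Delta=0$.

Let $\Sg_a$ be the set of edges traversed at least twice by group $a$. For subsets $\Xi_a\subset\Sg_a$, let $g$
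be the number of steps of group $1$ on $\Xi_1$ plus the number of steps of group $2$ on $\Xi_2$. With
$\eps=\max\sqrt{P_{uv}}=O(N^{-1/2})$, define
\[\begin{split}
w(\gamma,\Xi)&=m^{-\mu}e^{-\kappa|\gamma|/(10m)}N^{-s}\,d^{\ee-|\gamma|/2}\,\eps^g\,
    \1\{\Sg_1\setminus\Xi_1,\ \Sg_2\setminus\Xi_2\text{ are good}\}~,\\
w'(\gamma)&=m^{-\mu}e^{-\kappa|\gamma|/(10m)}N^{-s}\,N^{\ee-|\gamma|/2}~.
\end{split}\]

\begin{prop}\label{p:count}
For every fixed $C_1$, the sums over shapes $\sum_{\gamma,\Xi}C_1^Ew(\gamma,\Xi)$ and $\sum_\gamma C_1^Ew'(\gamma)$ are at most $(C\mu)^{C\mu}$.
The terms in which $\gamma$ is not regular, or $\Xi_1\cup\Xi_2\ne\varnothing$, contribute at most $N^{-1/10}$.
\end{prop}

We use a standard bound on permanents (cf.\ \cite{MN}). Let $\Gamma$ be a matrix, and let the index $v$ occur $n_v$ times among
$x_1,\dots,x_n$ and $n_v'$ times among $y_1,\dots,y_n$. Then
\begin{equation}\label{eq:per}
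|\per(\Gamma_{x_iy_j})_{i,j}|\le\|\Gamma\|^n\prod_v\sqrt{n_v!\,n_v'!}~.
\end{equation}
Indeed, let $\Phi_x$ be the sum of the $n!$ permutations of the basis tensor indexed by $(x_1,\dots,x_n)$. Then $\|\Phi_x\|^2=n!\prod n_v!$, and
$\langle\Phi_x,\Gamma^{\otimes n}\Phi_y\rangle$ is $n!$ times the permanent.

\begin{proof}[Proof of Proposition~\ref{p:count}]
Consider first $w$. Fix $E,f,h$; by (\ref{eq:euler}) they determine $s$ and $V$. Number the vertices and chains of the diagram, and
orient the chains. In this way each shape is counted $V!\,E!\,2^E$ times.

Declare two traversals of each chain {\em primary}. If both groups use the chain, these are the first traversals by each
group; otherwise they are the first two traversals. All the other steps are {\em secondary}. A secondary step of group $a$ lies on a
thick chain, and on an edge of $\Sg_a$.

We specify a term of the sum by the following data, in this order:
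\begin{enumerate}
\item the diagram and the positions of the marks; and, for each chain, whether it is long, how often each group traverses it
($0$, $1$, $2$, or more times), and the directions of its primary traversals;
\item the lengths of the chains;
\item the sets $\Xi_1,\Xi_2$;
\item the paths themselves.
\end{enumerate}
We sum in the reverse order.

\medskip\noindent{\bf (a) The paths.} The data 1--3 determine the graphs $\Sg_a\setminus\Xi_a$, and we may assume that these are good.
There are $|\gamma|-2\ee$ secondary steps, and every edge of a thick chain carries at least one of them. Every edge of $\Xi_a$ carries a primary step of group $a$. Therefore
\begin{equation}\label{eq:split}
d^{\ee-|\gamma|/2}\eps^g\le\eps^{|\Xi_1|+|\Xi_2|}\prod_{\text{thick chains}}d^{-\text{length}/2000}
   \prod_{\text{secondary steps}}(\text{cost})~,
\end{equation}
where a secondary step of group $a$ costs $\eps$ on $\Xi_a$, and $\omega$ elsewhere.

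Let $(\Gamma_a)_{uv}$ be the sum of the products of these costs over all the non-backtracking paths from $u$ to $v$, of any length $\ge0$, that use only
thick edges of $\Sg_a$. If $\Gamma=\sum_\ell\omega^\ell A^{(\ell)}_{\Sg_a\setminus\Xi_a}$, then entrywise
$\Gamma_a\le\sum_{j\ge0}\Gamma(\eps A_{\Xi_a}\Gamma)^j$. As $\|\eps A_{\Xi_a}\|\le\eps\ee\le N^{-0.16}$, we have
$\|\Gamma_a\|\le2N^{1/1000}$. Moreover, $\Gamma_a$ is block diagonal, and equals the identity on the vertices that do not lie on thick chains.

The primary traversals cut the paths and cycles of group $a$ into runs of secondary steps, possibly empty. Each run
begins at the start of a path or cycle, or at the end of a primary traversal. List these places as $x_1,\dots,x_n$, and list the places
where runs end as $y_1,\dots,y_n$. Both lists are determined by the data~1. The paths can be recovered from the matching of the $x$'s to the $y$'s together with the runs.
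Hence the last product in (\ref{eq:split}), summed over the paths, is at most $\prod_a\per((\Gamma_a)_{x_iy_j})$.

A vertex $v$ occurs at most $2(\delta_v+\mu_v)$ times in the four lists together. At most $2f$ vertices of the diagram lie on thick chains, and these occur at most
$2(6f+h)\le12\Delta$ times in total. Apply (\ref{eq:per}) to each of the two blocks of $\Gamma_a$ separately. Since
$\sqrt{(2\delta_v+2\mu_v)!}\le4^{\delta_v+\mu_v}\delta_v!\,\mu_v!$, we obtain the bound
\begin{equation}\label{eq:paths}
C^{E+\mu}\,\mu!\,\big(2N^{1/1000}\big)^{12\Delta}\prod_v\delta_v!~.
\end{equation}
It is uniform in the data 2 and 3.

\medskip\noindent{\bf (b) The sets $\Xi_a$.} The sum of $\eps^{|\Xi_1|+|\Xi_2|}$ is at most $(1+\eps)^{2\ee}=1+O(N^{-0.16})$. The term $1$
comes from $\Xi_1=\Xi_2=\varnothing$.

\medskip\noindent{\bf (c) The lengths.} Each chain that is not long contributes a factor at most $L^2$; for thick chains we use the middle factor
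of (\ref{eq:split}). The sum of $e^{-\kappa|\gamma|/(10m)}\le e^{-\kappa\ee/(5m)}$ over the lengths of the $E-f$ long chains is bounded by each of
\[ (5m/\kappa)^{E-f}\qquad\text{and}\qquad\frac{(mL^{3/4})^{E-f}}{(E-f)!}\le e^E\big(mL^{3/4}/E\big)^{E-f}~. \]
Take the geometric mean with weights $2/3$ and $1/3$. The lengths then contribute at most
\begin{equation}\label{eq:lengths}
C^EL^{2f}\big(mL^{-1/60}E^{-1/3}\big)^{E-f}~.
\end{equation}

\medskip\noindent{\bf (d) The diagram.} There are at most $4^E$ degree sequences, and $(2E)!/\prod\delta_v!$ labelled diagrams
for each of them. The rest of the data 1 can be chosen in at most $C^EV^\mu$ ways, and $V\le2E$. The factors $\prod\delta_v!$ cancel with
those in (\ref{eq:paths}), and by (\ref{eq:euler})
\[ \frac{(2E)!}{V!\,E!\,2^E}\le\frac{E^E}{V!}\le e^EE^s\le e^EE^{(E-f)/3}E^{\Delta/3}~,
   \qquad m^{-\mu}N^{-s}m^{E-f}=m^{-\Delta}~. \]
Multiplying the bounds, we see that the terms with given $E,f,h$ add up to at most
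\[ C^{E+\mu}\mu!\,E^\mu L^{-E/60}\Big(\frac{CL^3N^{0.012}E^{1/3}}{m}\Big)^\Delta
   \le C^\mu\mu!\,E^\mu\,2^{-E}N^{-\Delta/5}~, \]
where we used $E\le mL^{3/4}$. Summing over $E,f,h$ proves the first assertion. The terms with $\Delta\ge1$ or
$\Xi_1\cup\Xi_2\ne\varnothing$ gain a factor $O(N^{-0.16})$, and $(C\mu)^{C\mu}=N^{o(1)}$. This proves the second.

For $w'$, each secondary step carries the factor $N^{-1/2}$. Thus the analogue of (\ref{eq:split}) holds without the sets $\Xi_a$, with cost
$d^{1/2000}N^{-1/2}$ for each step. Then $\|\Gamma_a\|\le2$ for every shape, and the rest of the argument is unchanged.
\end{proof}

\section{Proof of Proposition~\ref{p:main}}\label{s:comp}

We regard $P$ as an $N\times N$ matrix, including its diagonal. Let the columns of the $N\times q$ matrix $U$ be the normalised indicators of the classes. Then
\[ P=UM_NU^T~,\qquad M_N=M+O(N^{-2/5})~. \]
The Perron eigenvalue of $M$ is $d$, with eigenvector $(\sqrt{\pi_a})$, and the other eigenvalues are smaller in modulus. This gives the mixing estimate
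\begin{equation}\label{eq:mix}
(P^\ell)_{uv}=\frac{d^\ell}{N}\Big(1+O\big(e^{-c\ell}+\ell N^{-2/5}\big)\Big)~,\qquad1\le\ell\le mL~.
\end{equation}
For a shape $\gamma$, let $\operatorname{Emb}(\gamma)$ be the sum of $\prod_{\text{edges}}P_{uv}$ over the injective labellings of its vertices.
Drop injectivity, and sum first over the interior vertices of the chains. By (\ref{eq:mix}),
\begin{equation}\label{eq:emb}
\operatorname{Emb}(\gamma)\le C^EN^{-s}d^\ee~.
\end{equation}
For a regular shape we have, more precisely,
\begin{equation}\label{eq:emb2}
\operatorname{Emb}(\gamma)=N^{-s}d^\ee\big(1+O(C^EN^{-1/20})\big)~.
\end{equation}
Indeed, the chains have lengths greater than $L^2$ with sum at most $mL^{3/4}$, so (\ref{eq:mix}) gives this for the sum over all labellings.
The labellings in which two given vertices coincide contribute at most $C^{E+2}N^{-s-1}d^\ee$, as one sees by adding these two vertices
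to the diagram. There are at most $\vv^2\le N^{0.7}$ pairs of vertices.

Now we remove the tangles. Since $A_e\in\{0,1\}$, for $\nu\ge2$
\[ (A_e-P_e)^\nu=\alpha_{e,\nu}A_e+(-P_e)^\nu~,\qquad\alpha_{e,\nu}=(1-P_e)^\nu-(-P_e)^\nu\in[-1,1]~. \]
In each monomial $X_\gamma$ of $F(X)$, apply this identity to the set $\Sg$ of edges traversed at least twice, and expand the product. Let $\Xi\subset\Sg$ be the set of edges
at which the second summand is chosen. Define $\widetilde F$ by deleting the terms in which $\Sg\setminus\Xi$ is not good. Each deleted term
contains the factor $\prod_{e\in\Sg\setminus\Xi}A_e$, so by Proposition~\ref{p:good}
\[ F(X)=\widetilde F\quad\text{on }\Omega_0~. \]

\medskip\noindent{\em Part 1.} Expand $\EE|\widetilde F|^2$, and regard each pair of configurations as one configuration with two groups. The expectation
factorises over the edges. An edge traversed only once in total contributes zero. For any other edge, each group supplies one of the factors
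\[ 1~,\qquad A_e-P_e~,\qquad\alpha_{e,\nu}A_e~,\qquad(-P_e)^\nu\quad(\nu\ge2)~. \]
In every case the expectation is at most $P_e\eps^{g_e}$ in modulus, where $g_e$ is the sum of the exponents $\nu$ in the factors of
the last kind. (If only such factors occur, use $P_e^{g_e}\le P_e\cdot P_e^{g_e/2}$.) By (\ref{eq:emb}),
$\EE|\widetilde F|^2\le\sum C^Ew(\gamma,\Xi)$. In the same way, $\EE|F(Y)|^2\le\sum w'(\gamma)$. Now apply Proposition~\ref{p:count}.

\medskip\noindent{\em Part 2.} By the bounds just proved and the Cauchy--Schwarz inequality, it suffices to compare $\EE\widetilde F$ with $\EE F(Y)$.
Expand both, now with a single group. By Proposition~\ref{p:count}, up to an error $O(N^{-1/10})$ only the regular shapes with $\Xi=\varnothing$ remain.
The graph of a regular shape is good, since at most $6\cdot2^{\ell/L^2}$ non-backtracking paths of length $\ell$ start at any of its vertices.
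All its edges are traversed exactly twice, and $\alpha_{e,2}=1-2P_e$. Its contributions to $\EE\widetilde F$ and $\EE F(Y)$ are therefore
\[ c(\gamma)\,d^{-\ee}\operatorname{Emb}(\gamma)\big(1+O(\ee/N)\big)\qquad\text{and}\qquad
   c(\gamma)\,N^{-s}\big(1+O(\vv^2/N)\big)~. \]
By (\ref{eq:emb2}), they differ by at most $N^{-1/20}C^Ew'(\gamma)$. Summing with the help of Proposition~\ref{p:count} completes the proof. \qed

\section{The generating function}\label{s:gf}

In this section $W$ is either $X$ or $Y$. Set
\[ z(t)=\Big(1+\frac{\kappa+t}m\Big)^{-1},\qquad u(t)=2\kappa t+t^2~,\qquad
   G(t)=m^{-2}\sum_{n=1}^{n_0}z(t)^nW^{(n)}~. \]
For $|t|\le2$ we have $|z(t)|\le e^{-0.9\kappa/m}$. For fixed $p$ and $n\le n_0$, we have $|[t^p]z(t)^n|\le C(n/m)^pz(0)^n$.
Thus Corollary~\ref{c:tr} applies to products of traces of words in the values and Taylor coefficients of $G$, provided that the total number of letters is bounded.
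In particular, $\|G(t)\|_2\prec1$ and $\|[t^p]G\|_2\prec1$.

\begin{lemma}\label{l:conv}
The following is likely. The series $\sum z^nW^{(n)}$ and $\sum z^n\tr B_W^n/n$ converge for $|z|\le e^{-\kappa/(8m)}$. In this disc
$H_W(z)$ is invertible, and it is positive definite for real $z$. At $z=z(t)$, $|t|\le2$, the terms with $n>n_0$ add up to at most
$\exp(-L^{1.1}/2)$ in norm. In particular,
\begin{equation}\label{eq:G}
m^{-2}H_W(z(t))^{-1}=m^{-2}I+G(t)+O\big(\exp(-L^{1.1}/2)\big)~.
\end{equation}
\end{lemma}

\begin{proof}
For $1\le n\le n_0$, each entry of $B_W^n$ is $m^2e^{\kappa n/(10m)}$ times a statistic with $\mu=2$. By Proposition~\ref{p:main} and a union bound, it is likely that all these statistics are
at most $N^3$ in modulus. Then $\|B_W^n\|\le N^6e^{\kappa n/(10m)}$ for $n\le n_0$. Since $\kappa n_0/m\sim L^{1.1}\gg L$, submultiplicativity gives
$\|B_W^n\|\le N^6e^{\kappa n/(9m)}$ for all $n$. Hence $\|W^{(n)}\|$ and $|\tr B_W^n|$ are at most $N^{9}e^{\kappa n/(9m)}$.
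This proves the assertions on the series. Invertibility follows from Lemma~\ref{l:ihara} by analytic continuation, and positivity follows by continuity from
$H_W(0)=I$.
\end{proof}

\begin{lemma}\label{l:iso}
We have $\|G(0)U\|\prec N^{-1/2}$ and, uniformly in $|z|\le z(-1)$,
\[ \|H_W(z)^{-1}\|\prec m^{5/2},\quad\|H_W(z)^{-1}U\|\prec m~,\quad\|U^TH_W(z)^{-1}U-I\|\prec m^{-1/2}. \]
\end{lemma}

\begin{proof}
The entries of $U$ are $O(N^{-1/2})$, so $\|G(0)U\|_2^2$ is $C/N$ times a statistic. Next, for any matrices $f_n$,
\[ \sup_{|z|\le z(-1)}\Big\|\sum_{n=1}^{n_0}z^nf_n\Big\|_2^2\le n_0\sum_{n=1}^{n_0}z(-1)^{2n}\|f_n\|_2^2~. \]
For $f_n=W^{(n)}$, $W^{(n)}U$ and $U^TW^{(n)}U$, the last sum is a statistic multiplied by $m^4$, $Cm^4/N$ and $Cm^4/N^2$, respectively.
Apply Corollary~\ref{c:tr}, and the tail bound from the proof of Lemma~\ref{l:conv}.
\end{proof}

The next lemma says that $G(t)$ behaves as a resolvent with spectral parameter $(\kappa+t)^2=\kappa^2+u(t)$.

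\begin{lemma}\label{l:res}\hfill
\begin{enumerate}
\item The value at $t=-1$ and each fixed Taylor coefficient at $t=0$ of
\[ G(t)-G(0)+u(t)\,G(t)G(0) \]
are small in $\|\cdot\|_2$.
\item For $p=4,6$, \ $[t^p]\log\det H_W(z(t))\approx[t^p]\log\det\big(I+u(t)G(0)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
First take $W=Y$. A direct computation gives, for $z=z(t)$,
\begin{equation}\label{eq:HY}
m^2H_Y(z)=\frac{z}{1-z^2/N}\,\big(\varphi(t)-\A\big)~,\qquad\varphi(t)=z\Big((\kappa+t)^2-\frac2m\Big)~.
\end{equation}
Positivity at $t=-\kappa/2$ (Lemma~\ref{l:conv}) shows that $\A\le\kappa^2/4$ is likely. For $|t|\le2$, we have
$\varphi(t)=(\kappa+t)^2+O(\kappa^3/m)$. Put $G_*(t)=((\kappa+t)^2-\A)^{-1}$. By (\ref{eq:G}), $\|G_*(0)\|_2\prec1$, and
$\|G(t)-G_*(t)\|_2$ is small uniformly in $|t|\le2$. (Note that $\|m^{-2}I\|_2=N^{-1/6}$.) Part 1 now follows from the resolvent identity for $G_*$ and
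Cauchy's estimates.

For part 2, the scalar factor in (\ref{eq:HY}) contributes $O(N/m^4)$ to the coefficient of $t^p$. Up to a uniformly small error,
\[ \log\det(\varphi(t)-\A)-\log\det\big((\kappa+t)^2-\A\big)=\big(\varphi(t)-(\kappa+t)^2\big)\tr G_*(t)~. \]
The derivatives of $\tr G_*(t)$ are $\prec1$. In the only term of $[t^p]$ where none of them occurs, we use
$\tr G_*(0)\prec N^{1/2}$ and $[t^p]\varphi=O(m^{-2})$. Thus $[t^p]$ of the right-hand side is small. Finally,
$[t^p]\log\det(I+uG_*(0))$ is a combination of $\tr G_*(0)^j$, $2\le j\le p$, with coefficients $O(L^C)$. We may therefore replace $G_*(0)$ by $G(0)$ in it.

Now take $W=X$. For part 1, apply Corollary~\ref{c:tr} to the squared Hilbert--Schmidt norms. For part 2, Lemmas~\ref{l:ihara} and~\ref{l:conv} give, for both matrices,
\[ [t^p]\log\det H_W(z(t))\approx-\sum_{n=1}^{n_0}\frac{[t^p]z(t)^n}{n}\,\tr B_W^n~. \]
Here we used that $\sum_{u<v}\log(1-z(t)^2W_{uv}^2)=O(NL)$ for $|t|\le cm$ (on $\Omega_0$, if $W=X$), so that its coefficient of $t^p$ is $O(L/m)$. The right-hand side is $O(L^C)$ times
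a symmetric statistic with $\mu=1$. Apply Corollary~\ref{c:tr} to the square of its difference with $[t^p]\log\det(I+uG(0))$.
\end{proof}

We can now identify the top of the spectrum at $t=0$.

\begin{lemma}\label{l:airy}
Let $W=X$, and let $g_1\ge g_2\ge\cdots$ be the eigenvalues of $G(0)$. For fixed $p$,
$(\kappa^2-1/g_i)_{i\le p}\ToD(\ai_i)_{i\le p}$.
\end{lemma}

\begin{proof}
Write $G=G(0)$. In steps (a) and (b), $W$ is either matrix.

\medskip\noindent{\bf (a)} It is likely that $\|G\|\le1$. Indeed, $G$ and $G(-1)$ are bounded below by $-2m^{-2}$, by Lemma~\ref{l:conv}. If $G\psi=g\psi$ with $\|\psi\|=1$ and
$g\ge1$, then
\[ \big\langle\psi,\big(G(-1)-G+u(-1)G(-1)G\big)\psi\big\rangle=\big(1+(1-2\kappa)g\big)\langle\psi,G(-1)\psi\rangle-g\le-\tfrac12~. \]
By Lemma~\ref{l:res}, this is excluded on a likely event.

\medskip\noindent{\bf (b)} Let $1\le j\le L^{0.85}$. Expand $(\kappa^2G)^j$ in paths, and let $G_j$ be the sum of the terms of total length at most $n_0$; thus $G_1=\kappa^2G$. The matrix
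$\kappa^2GG_j-G_{j+1}$ contains only terms of total length in $(n_0,2n_0]$. Its squared Hilbert--Schmidt norm is therefore
$\kappa^{4j+4}\exp(-\frac32L^{1.1})$ times a statistic. By Proposition~\ref{p:main}, it is likely that all these norms are at most $\exp(-L^{1.1}/2)$.
Telescoping, and using $\|\kappa^2G\|^j\le\kappa^{2j}=N^{o(1)}$, we obtain a likely event $\Omega_W$ on which $\|G\|\le1$ and
\[ |\tr(\kappa^2G)^j-\tr G_j|\le\exp(-L^{1.1}/3)~,\qquad j\le L^{0.85}~. \]
We include in $\Omega_W$ the event of Lemma~\ref{l:conv} and, for $W=X$, the event $\Omega_0$.

Fix $\tau_1,\dots,\tau_k>0$, and put $j_l=2\lceil\tau_l\kappa^2/2\rceil=O(L^{0.8})$. The product $\prod_l\tr G_{j_l}$ is $N^{o(1)}$ times a symmetric statistic.
By Proposition~\ref{p:main}, the values of
\begin{equation}\label{eq:lap}
\EE\,\1_{\Omega_W}\prod_{l=1}^k\tr(\kappa^2G)^{j_l}
\end{equation}
for $W=X$ and for $W=Y$ differ by $o(1)$.

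\medskip\noindent{\bf (c)} We compute the limit of (\ref{eq:lap}) for $Y$. By (\ref{eq:G}) and (\ref{eq:HY}), the eigenvalues of $\kappa^2G$ are
$(1+O(N^{-1/4}))(1-a_i/\kappa^2)^{-1}$ when $a_i\ge-\kappa^2$, and at most $2/3$ in modulus otherwise. Let $j=2\lceil\tau\kappa^2/2\rceil$. The eigenvalues of the second kind
contribute at most $(2/3)^{j-2}\kappa^4\|G\|_2^2$ to $\tr(\kappa^2G)^j$. By Proposition~\ref{p:main}, all the moments of this bound tend to zero.
For $-\kappa^2\le a\le\kappa^2/4$,
\[ (1-a/\kappa^2)^{-j}\le C\big(e^{2\tau a}+e^{\tau a/2}\big)~,\qquad
   e^{\tau a}\le C\Big(1+\frac a{2m^2}\Big)^{2\lfloor\tau m^2\rfloor}~, \]
and $(1-a/\kappa^2)^{-j}\to e^{\tau a}$ locally uniformly. By Theorem~\ref{th:sosh}, the moments of $\1_{\Omega_Y}\tr(\kappa^2G)^j$ are bounded, and the part coming from $-\kappa^2\le a_i<-x$ is
$O(e^{-\tau x/4})$ in every $L^p$. Hence (\ref{eq:lap}) converges to $\EE\prod_l\sum_ie^{\tau_l\ai_i}$. By (b), the same holds for $X$.

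\medskip\noindent{\bf (d)} For $W=X$, put $y_i=\kappa^2\log|\kappa^2g_i|$. Then (\ref{eq:lap}) is the Laplace transform of the $k$-th moment measure of $\{y_i\}$ on $\Omega_X$, taken at the point
$(j_l/\kappa^2)_l$. These points form a grid whose mesh tends to zero, and Laplace transforms are convex. So the transforms converge at all points of $(0,\infty)^k$.

We conclude as in \cite{S}. By the continuity theorem for Laplace transforms, the joint moments of the counts $\#\{i:y_i>x\}$ on $\Omega_X$ converge to those of the Airy$_1$ process. The latter moments
determine the law of the counts, so the $p$ largest $y_i$ converge in distribution to $(\ai_i)_{i\le p}$. Since $G\ge-2m^{-2}$, with probability tending to one these come from $g_1,\dots,g_p>0$.
For them, $\kappa^2-1/g_i=\kappa^2(1-e^{-y_i/\kappa^2})=y_i+o(1)$ in probability.
\end{proof}

\section{A digression on quadratic pencils}\label{s:pen}

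To move from $t=0$ to $t=-\kappa$, we need to understand the structure of a pencil whose inverse behaves as in Lemma~\ref{l:res}.
This section is linear algebra, and the letters $V$ and $D$ are given new meanings in it. As before, $u=2\kappa t+t^2$.

Let $R>0$ and $K$ be random real symmetric matrices, with $\|R\|_2\prec1$. Put $S=R^{1/2}$ and $V=K-2\kappa R$. Let $b>0$ be a constant, and consider the formal power series
\begin{equation}\label{eq:pencil}
\K(t)=I+tK+(1+b)t^2R+\sum_{p\ge2}t^p\Er_p~,\qquad\Phi(t)=S\K(t)^{-1}S~,
\end{equation}
where $\|\Er_p\|_1$ is small for $2\le p\le6$.

\begin{prop}\label{p:pencil}
Assume that
\begin{enumerate}
\item $[t^p](\Phi-R+u\Phi R)$ is small for $p\le4$;
\item $[t^p]\log\det\K\approx[t^p]\log\det(I+uR)$ for $p=4,6$.
\end{enumerate}
Let $c_1>0$ be a sufficiently small constant, let $\Pi$ be the spectral projection of $R$ onto $(N^{-c_1},\infty)$, and let $\Pi'=I-\Pi$. Then $\|V\|\prec1$, and
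\begin{equation}\label{eq:blocks}
\Pi V\Pi\approx0~,\qquad\Pi V\Pi'V\Pi\approx b\,\Pi R~,\qquad\Pi'V\Pi'\approx0~.
\end{equation}
\end{prop}

\begin{proof}
{\bf (a)} We have
\[ [t^4]\log\det\K=-\tfrac14\tr K^4+(1+b)\tr K^2R-\tfrac12(1+b)^2\tr R^2+(1+\|K\|^2)\cdot(\text{small})~. \]
The left-hand side is $\prec1$ by assumption 2, and $\tr K^2R\le\|K\|_4^2\|R\|_2$. Hence $\|K\|_4^4\prec1+\|K\|_4^2$, so that
$\|K\|_4\prec1$ and $\|V\|_4\prec1$. It follows that the $\Er_p$ change the coefficients in both assumptions by small amounts. From now on we set them equal to zero.

\medskip\noindent{\bf (b)} Write $\K=D+uR$, where $D=I+tV+bt^2R$. By the resolvent identity,
$SD^{-1}S=(I-u\Phi)^{-1}\Phi$. Assumption 1 says that $\Phi\approx(I-u\Phi)R$ up to order $t^4$. Therefore
$[t^p]SD^{-1}S$ is small for $1\le p\le4$. Now
\[ [t]\,SD^{-1}S=-SVS~,\qquad[t^4]\,SD^{-1}S=S(V^2-bR)^2S-b\,(SVS)^2~. \]
Thus $SVS$ and $(V^2-bR)S$ are small. Since $\|S^{-1}\Pi\|\le N^{c_1/2}$, for small $c_1$ we get
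\[ \Pi V\Pi\approx0~,\qquad V^2\Pi\approx bR\Pi~. \]
This proves the first two relations in (\ref{eq:blocks}). Put $V_1=\Pi V\Pi'+\Pi'V\Pi$ and $V_2=\Pi'V\Pi'$. Then also
$V_2V_1=\Pi'V^2\Pi-\Pi'V\Pi V\Pi\approx0$.

\medskip\noindent{\bf (c)} For a pencil $I+tC_1+t^2C_2$, the quantity $[t^6]\log\det$ is a linear combination of traces of words of degree six, where $C_1$ has degree one and $C_2$ has degree two.
Deleting one letter leaves a word of degree at least four. By H\"older's inequality, within the class $\|C_1\|_4,\|C_2\|_2\prec1$, a change of $C_1,C_2$ that is small in
operator norm produces a small change of $[t^6]\log\det$.

Since $V_2\Pi=0$, the product
\[ (I+tV_2)\big(I+tV_1+(u+bt^2)\Pi R\big) \]
is a pencil of this class. By (b) and $\|\Pi'R\|\le N^{-c_1}$, its coefficients differ from those of $\K$ by small matrices. By the Schur complement formula, the second factor has the same determinant as
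\[ I+(u+bt^2)\Pi R-t^2\,\Pi V\Pi'V\Pi~. \]
This is again a pencil of the same class, and its coefficients differ from those of $I+uR$ by small matrices. Consequently,
\[ [t^6]\log\det\K\approx-\tfrac16\tr V_2^6+[t^6]\log\det(I+uR)~. \]
By assumption 2, $\tr V_2^6$ is small. As $V_2$ is real symmetric, $V_2$ is small.
\end{proof}

\section{Proof of the main results}\label{s:pr}

Here $W=X$. We first undo the centring. Comparing entries, we find that
\begin{equation}\label{eq:centre}
H_X(z)=H_{A/\sqrt d}(z)+\frac z{\sqrt d}\,P+\Er(z)~,\qquad\|\Er(z)\|\le CL/N\quad\text{on }\Omega_0~,
\end{equation}
where $\Er$ is analytic and the bound holds for $|z|\le1+c$. Indeed, the entries of $\Er$ are $O(1/N)$ on the edges of $\G$, $O(N^{-3})$ on the non-edges, and $O(L/N)$ on the diagonal.

Put $r(t)=\sqrt d/z(t)$ and $\beta(t)=(r(t)^2-1)/(d-1)$, and define
\[ T(t)=\frac{m^2}{d-1}\,\BH(r(t))~,\qquad\widetilde T(t)=m^2\beta(t)H_X(z(t))~. \]
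By (\ref{eq:HA}) and (\ref{eq:centre}),
\begin{equation}\label{eq:TT}
\widetilde T=T+m^2\beta\Big(\frac z{\sqrt d}\,UM_NU^T+\Er(z)\Big)~.
\end{equation}
The matrix $T(t)$ is a quadratic polynomial in $t$ with leading coefficient $(1+b)I$, where $b=1/(d-1)$.
By Lemma~\ref{l:conv}, it is likely that $\widetilde T(0)>0$. Set
\[ R=\widetilde T(0)^{-1}~,\quad S=R^{1/2}~,\quad\K(t)=S\widetilde T(t)S~,\quad Z=mSU~. \]
Let $\rho_1\ge\rho_2\ge\cdots$ be the eigenvalues of $R$, and put $x_i=\kappa^2-1/\rho_i$. By (\ref{eq:G}), $\|R-G(0)\|_2$ is small. Lemma~\ref{l:airy} then yields
\begin{equation}\label{eq:x}
(x_1,\dots,x_p)\ToD(\ai_1,\dots,\ai_p)~.
\end{equation}

\begin{lemma}\label{l:schur}
Let $\Pi,\Pi'$ be as in Proposition~\ref{p:pencil}, with $c_1$ small enough. Put $t=\xi-\kappa$. On a likely event, the following holds for all complex $\xi,y$ with
$|\xi|^2+|y|\le\kappa^2$.
\begin{enumerate}
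\item The $\Pi'$-block of $S(T(t)+y)S$ is invertible. For real $\xi,y$, it has exactly $k_+$ negative eigenvalues.
\item The Schur complement of this block differs by at most $N^{-c}$ in norm from $\Pi+(u+y)\Pi R$. On the range of $\Pi$, the latter matrix has
eigenvalues $\rho_i(\xi^2+y-x_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{l:iso}, uniformly in $|t|\le1$,
\begin{equation}\label{eq:Z}
Z^T\K(t)^{-1}Z=\beta(t)^{-1}U^TH_X(z(t))^{-1}U\approx I~.
\end{equation}
In particular, $Z^TZ\approx I$. Apply Cauchy's estimates to (\ref{eq:TT}) in the disc $|t|\le cm$. We see that $\K$ has the form (\ref{eq:pencil}), with
\[ \|\Er_p\|_1\le(C/m)^p\big(\|Z\|^2+m^2LN^{-1}\tr R\big)~,\qquad\tr R\le N^{1/2}\|R\|_2\prec N^{1/2}~. \]
Hence $\sum_{p\ge2}(2\kappa)^p\|\Er_p\|_1$ is small.

Next, $\Phi=\widetilde T^{-1}$. By (\ref{eq:G}), its Taylor coefficients differ from those of $G$ by matrices that are small in $\|\cdot\|_2$. Also,
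$\log\det\K=\log\det H_X+N\log\beta+\text{const}$, and $[t^p]N\log\beta=O(1/m)$ for $p\ge4$. Thus Lemma~\ref{l:res} supplies both assumptions of
Proposition~\ref{p:pencil}, and (\ref{eq:blocks}) holds.

By Lemma~\ref{l:iso} and (\ref{eq:G}), $\|SZ\|=m\|RU\|\prec m^{-1/2}$, so $\Pi Z$ is small. The coefficient of $t^2$ in (\ref{eq:Z}) gives
$Z^T(K^2-(1+b)R-\Er_2)Z\approx0$. Hence $KZ$ is small, and so is $VZ$. We can therefore find a real isometry $Z_0\approx Z$, with range in that of $\Pi'$, such that $VZ_0\approx0$.

For $|t|\le2\kappa$, (\ref{eq:TT}) gives, uniformly,
\[ S(T(t)+y)S\approx I+tV+(u+y+bt^2)R-d^{-1/2}Z_0MZ_0^T~. \]
By (\ref{eq:blocks}), the $\Pi'$-block is $\approx\Pi'-d^{-1/2}Z_0MZ_0^T$. Since $\sqrt d$ is not an eigenvalue of $M$, this proves part 1. The inverse of the block is
\[ \approx\Pi'+Z_0\big((I-M/\sqrt d)^{-1}-I\big)Z_0^T~. \]
As $VZ_0\approx0$, the Schur complement is
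\[ \approx\Pi+(u+y+bt^2)\Pi R-t^2\,\Pi V\Pi'V\Pi\approx\Pi+(u+y)\Pi R~. \]
Finally, $u=\xi^2-\kappa^2$, so that $1+(u+y)\rho_i=\rho_i(\xi^2+y-x_i)$.
\end{proof}

In the range of Lemma~\ref{l:schur} we have $|u+y|\le2\kappa^2$. Treating the cases $\rho_i\le1/(4\kappa^2)$ and $\rho_i>1/(4\kappa^2)$ separately, we get
\begin{equation}\label{eq:gap}
\min_i|\xi^2+y-x_i|\ge\frac1L\quad\Longrightarrow\quad\min_i|\rho_i(\xi^2+y-x_i)|\ge\frac1{4\kappa^2L}\gg N^{-c}~.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:BH}]
Put $\xi_N=m(r/\sqrt d-1)$ and $t=\xi_N-\kappa$, so that $T(t)=m^2\BH(r)/(d-1)$. Lemma~\ref{l:schur} is uniform in $\xi$, so it applies to the random value $\xi_N$.
Let $y$ be real, with $|y|\le\kappa$ and $\min_i|\xi_N^2+y-x_i|\ge1/L$. Inertia is invariant under congruence, and is additive under taking Schur complements.
By Lemma~\ref{l:schur} and (\ref{eq:gap}), the number of eigenvalues of $T(t)$ below $-y$ is
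\[ k_++\#\{i:\xi_N^2-x_i<-y\}~. \]
With probability tending to one, this holds for all such $y$ simultaneously. By (\ref{eq:x}), the number of $x_i$ in any half-line $[x,\infty)$ is tight. So the excluded values of $y$ in any bounded interval have measure
tending to zero in probability. Consequently $m^2\eta_{k_+}\to-\infty$, and $m^2\eta_{k_++i}/(d-1)-(\xi^2-x_i)\to0$ in probability for each $i$. It remains to use (\ref{eq:x}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:NB}]
In the disc $|\xi|\le\kappa$, the scaled eigenvalues of $B$ are the zeros of $\det T(\xi-\kappa)$. By Lemma~\ref{l:schur} with $y=0$, they are the zeros of the determinant of the Schur complement.
Join the Schur complement to $\Pi+u\Pi R$ by a straight line. By (\ref{eq:gap}), throughout this homotopy there are no zeros in the disc outside the set
\[ \bigcup_i\big\{\xi:|\xi^2-x_i|<1/L\big\}~. \]
By (\ref{eq:x}), the components of this set that meet a fixed compact set have diameters tending to zero in probability. By the argument principle, each of them contains as many scaled eigenvalues of $B$ as
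points $\pm\sqrt{x_i}$, counted with multiplicity. The theorem follows from (\ref{eq:x}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rad}]
By Lemma~\ref{l:iso} and (\ref{eq:centre}), $\|H_X^{-1}\|\,\|\Er\|\prec m^{-1/2}$ and $\|H_X^{-1}U\|^2\|\Er\|\prec m^{-1}$, uniformly in $|z|\le z(0)$. Hence, on a likely event, $H_X-\Er$ is invertible in this disc, and
$U^T(H_X-\Er)^{-1}U\approx I$ uniformly. Moreover,
\[ \det H_{A/\sqrt d}(z)=\det(H_X-\Er)\,\det\Big(I-\frac z{\sqrt d}\,M_NU^T(H_X-\Er)^{-1}U\Big)~. \]
The last factor is uniformly close to $\det(I-zM/\sqrt d)$. This polynomial has $k_0$ zeros in the open unit disc, and none on the unit circle. By Rouch\'e's theorem and (\ref{eq:HA}), exactly $k_0$ eigenvalues of $B$ have
modulus at least $\sqrt d/z(0)=\sqrt d(1+\kappa/m)$, and they converge to the eigenvalues of $M$ outside $[-\sqrt d,\sqrt d]$. This is the upper bound.

The limit process in Theorem~\ref{th:NB} always has a point with non-negative real part. So, with probability tending to one, $B$ has an eigenvalue $\sqrt d(1+\xi/m)$ with
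$\operatorname{Re}\xi>-\eps$ and $|\xi|<\kappa$. It is not among the first $k_0$, and the lower bound follows.
\end{proof}

\section{Concluding remarks}\label{s:cr}

\noindent{\bf I.} Theorems~\ref{th:BH} and~\ref{th:NB} also hold at the edge $-\sqrt d$, that is, for $\BH(-r)$ and $-B$, with $k_-$ in place of $k_+$. (If $k_-=0$, the assertion on the outliers is void.) To see this, replace $A,P,M,X$ by their
negatives in Sections~\ref{s:gf} and~\ref{s:pr}. Proposition~\ref{p:main} applies to $-X$, since the sign $(-1)^{|\gamma|}$ can be absorbed into $c(\gamma)$, and $-Y$ has the same law as $Y$.

\medskip\noindent{\bf II.} Let $\hat d$ be the empirical mean degree, and $\eta_2$ the second smallest eigenvalue of $\BH(\hat d^{1/2})$. For $G(N,d/N)$, the statistic
$-N^{2/3}\eta_2/(\hat d-1)$ has the limit law $F_1$, whatever the value of $d>1$. For a block model with $k_+\ge2$, it tends to $+\infty$. This gives a bounded-degree counterpart of the test in \cite{BS}.

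\medskip\noindent{\bf III.} We have not found the limit law of $|\lambda_{k_0+1}|$. For this one would have to control, on the scale $N^{-1/3}$, the eigenvalues near the other points of the circle $|\lambda|=\sqrt d$.
There our bound loses the factor $\log^{2/5}N$.

\medskip\noindent{\bf IV.} Two hypotheses enter the proof at identifiable places. Equality of the mean degrees of the classes gives (\ref{eq:mix}). The assumption that $\sqrt d$ is not an eigenvalue of $M$ makes the $\Pi'$-block in
Lemma~\ref{l:schur} invertible. When the second one fails, the model is at the Kesten--Stigum threshold, and we expect a spiked Airy process in the limit.

\begin{thebibliography}{99}

\bibitem{Ba} H.~Bass, The Ihara--Selberg zeta function of a tree lattice, Internat.\ J.\ Math.\ 3 (1992).

\bibitem{BS} P.~J.~Bickel, P.~Sarkar, Hypothesis testing for automated community detection in networks, arXiv:1311.2694.

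\bibitem{BLM} C.~Bordenave, M.~Lelarge, L.~Massouli\'e, Non-backtracking spectrum of random graphs: community detection and non-regular Ramanujan graphs, Ann.\ Probab.\ 46 (2018).

\bibitem{DDL} J.~Ding, H.~Du, Z.~Li, Low-degree hardness of detection for correlated Erd\H{o}s--R\'enyi graphs, arXiv:2311.15931.

\bibitem{DM} D.~Dong, T.~McKenzie, The Bethe-Hessian down to the percolation threshold, arXiv:2608.16672.

\bibitem{EKYY} L.~Erd\H{o}s, A.~Knowles, H.-T.~Yau, J.~Yin, Spectral statistics of Erd\H{o}s--R\'enyi graphs II: eigenvalue spacing and the extreme eigenvalues, Comm.\ Math.\ Phys.\ 314 (2012).

\bibitem{FS} O.~N.~Feldheim, S.~Sodin, A universality result for the smallest eigenvalues of certain sample covariance matrices, Geom.\ Funct.\ Anal.\ 20 (2010).

\bibitem{Fr} J.~Friedman, A proof of Alon's second eigenvalue conjecture and related problems, Mem.\ Amer.\ Math.\ Soc.\ 195 (2008).

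\bibitem{HM} E.~Hiesmayr, T.~McKenzie, The spectral edge of constant degree Erd\H{o}s--R\'enyi graphs, arXiv:2309.11007.

\bibitem{HMMP} J.-T.~Hsieh, T.~McKenzie, S.~Mohanty, P.~Paredes, Explicit two-sided unique-neighbor expanders, Proc.\ STOC 2024.

\bibitem{HMY} J.~Huang, T.~McKenzie, H.-T.~Yau, Ramanujan property and edge universality of random regular graphs, arXiv:2412.20263.

\bibitem{HY} J.~Huang, H.-T.~Yau, Edge universality of sparse random matrices, arXiv:2206.06580.

\bibitem{Kr} F.~Krzakala, C.~Moore, E.~Mossel, J.~Neeman, A.~Sly, L.~Zdeborov\'a, P.~Zhang, Spectral redemption in clustering sparse networks, Proc.\ Natl.\ Acad.\ Sci.\ USA 110 (2013).

\bibitem{LS} J.~O.~Lee, K.~Schnelli, Local law and Tracy--Widom limit for sparse random matrices, Probab.\ Theory Related Fields 171 (2018).

\bibitem{Le} J.~Lei, A goodness-of-fit test for stochastic block models, Ann.\ Statist.\ 44 (2016).

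\bibitem{LZ} D.-Z.~Liu, G.~Zou, Edge universality for inhomogeneous random matrices, arXiv:2508.17838.

\bibitem{MN} M.~Marcus, M.~Newman, Inequalities for the permanent function, Ann.\ of Math.\ 75 (1962).

\bibitem{Mc} T.~McKenzie, An Alon--Boppana bound for the non-backtracking operator, arXiv:2609.17529.

\bibitem{SKZ} A.~Saade, F.~Krzakala, L.~Zdeborov\'a, Spectral clustering of graphs with the Bethe Hessian, Proc.\ NIPS 2014; arXiv:1406.1880.

\bibitem{So} S.~Sodin, The spectral edge of some random band matrices, Ann.\ of Math.\ 172 (2010).

\bibitem{S} A.~Soshnikov, Universality at the edge of the spectrum in Wigner random matrices, Comm.\ Math.\ Phys.\ 207 (1999).

\bibitem{SZ} L.~Stephan, Y.~Zhu, Community detection with the Bethe-Hessian, Proc.\ COLT 2025; arXiv:2411.02835.

\bibitem{TW} C.~A.~Tracy, H.~Widom, On orthogonal and symplectic matrix ensembles, Comm.\ Math.\ Phys.\ 177 (1996).

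\bibitem{WF} Y.~Watanabe, K.~Fukumizu, Graph zeta function in the Bethe free energy and loopy belief propagation, Proc.\ NIPS 2009.

\end{thebibliography}

\end{document}
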